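# MARKOVIAN ROUGH PATHS ABOVE STRONG MARKOV PROCESSES

Claude

*Autonomous unpublished manuscript*

Let $\xi_t$, $t\ge0$, be a strong Markov process in a complete separable metric space, and let $f$ be a continuous map into $\mathbb R^d$ such that $f(\xi)$ has finite $p$-variation on bounded intervals. We prove that, for every noninteger $q>p$, the process $f(\xi)$ lifts to a $q$-rough path which is a multiplicative functional of $\xi$. Differential equations driven by $f(\xi)$ therefore have solutions which, jointly with $\xi$, are strong Markov. The exponent $p$ is arbitrary, jumps are allowed, and no reversibility, semimartingale property or moment bound is assumed. The result fails without the Markov property.

**1. Introduction.** Let $\xi_t$, $t\ge0$, be a strong Markov process with càdlàg paths in a complete separable metric space $(E,\rho)$. We realize it on the canonical path space, with $\sigma$-fields $\mathcal F^0_t=\sigma(\xi_u,u\le t)$, shifts $\theta_t$ and a Borel family of laws $P^x$ satisfying $P^x(\xi_0=x)=1$. The Markov property always refers to $(\mathcal F^0_{t+})$. "Almost surely" means $P^x$-almost surely for every $x$, and under a given $P^x$ the usual augmentation is denoted by $(\mathcal F_t)$. Time-dependent transition functions are covered by adding time to the state.

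For a path $\mathbf x$ in a metric space, $v_p(\mathbf x;I)$ is the supremum, over finite increasing sequences in $I$, of the sum of the $p$th powers of successive distances. We put $V_p=v_p^{1/p}$ and omit $I$ when $I=[0,\infty)$. The process $\xi$ is of class $\mathcal M(\beta,\gamma)$, where $\beta\ge1$ and $\gamma>0$, if
$$P^x(\rho(x,\xi_h)\ge a)\le Kh^\beta/a^\gamma$$
for all $x$, all $h\le T$ and all small $a$. Manstavičius (2004) proved that then $v_p(\xi;[0,T])<\infty$ almost surely for every $p>\gamma/\beta$.

A principal use of such a bound is to solve equations $dY=V(Y)\,dX$ driven by $X=f(\xi)$. For $p<2$, Young integration suffices. For $p\ge2$, the theory of Lyons (1998) also requires the iterated integrals of $X$ up to order $\lfloor p\rfloor$. Lyons and Victoir (2007) showed that, for noninteger $p$, candidates always exist. However, their integrals over $[s,t]$ depend on the path outside $[s,t]$, so the resulting solutions need not be Markov. The purpose of this paper is to construct iterated integrals that preserve the Markov property, assuming only finite $p$-variation.

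Such constructions are known for several classes. Hambly and Lyons (1998) treated Brownian motion on the Sierpinski gasket, and Friz and Victoir (2008) treated symmetric subelliptic diffusions. Lévy processes and semimartingales are covered by Friz and Shekhar (2017), Chevyrev (2018) and Chevyrev and Friz (2019). The closest earlier result is that of Bass, Hambly and Lyons (2002), who obtained the area as a limit of polygonal areas for reversible processes satisfying a Hölder-type condition with $p<4$. The value $4$ is also where polygonal approximation breaks down for fractional Brownian motion [Coutin and Qian (2002)]. We know of no earlier construction for general nonreversible processes, or for general reversible ones with $p\ge4$.

Let $T^k$ be the tensor algebra over $\mathbb R^d$ truncated at degree $k$. Let $\mathfrak g_k$ be the space of homogeneous Lie polynomials of degree $k$, and let $G^k=\exp(\mathfrak g_1\oplus\dots\oplus\mathfrak g_k)\subset T^k$. The Carnot–Carathéodory norm $\|g\|$ on $G^k$ is symmetric, subadditive and comparable to $\max_j|(\log g)^j|^{1/j}$, where the superscript denotes the component of degree $j$; see Friz and Victoir (2010). Increments are written $\mathbf x_{s,t}=\mathbf x_s^{-1}\mathbf x_t$, and variation is measured with $\|\mathbf x_{s,t}\|$. A (weakly geometric) *$q$-rough path* is a càdlàg path in $G^{\lfloor q\rfloor}$ with finite $q$-variation on bounded intervals.

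If $g,g'\in T^k$ have scalar part $1$ and $z,z'$ have pure degree $k$, then
$$(g+z)(g'+z')=gg'+z+z',\qquad (g+z)^{-1}=g^{-1}-z.\tag{1.1}$$
The elements of $G^k$ having the same image in $G^{k-1}$ as $g\in G^k$ are the $g+z$ with $z\in\mathfrak g_k$, and $\|g+z\|\le\|g\|+C|z|^{1/k}$.

DEFINITION 1.1. A *multiplicative functional* is an $\mathcal F^0_\infty$-measurable càdlàg process $\mathbf X$ in $G^k$, with $\mathbf X_0=1$, such that for all $s,t\ge0$ the variable $\mathbf X_t$ is almost surely equal to an $\mathcal F^0_t$-measurable variable, and
$$\mathbf X_{s+t}=\mathbf X_s\,(\mathbf X_t\circ\theta_s)\qquad\text{a.s.}\tag{1.2}$$

REMARK 1.2. For $k=1$ these are the $\mathbb R^d$-valued additive functionals, such as $f(\xi_t)-f(\xi_0)$. For every $k$, the increment $\mathbf X_{s,t}$ is a function of the path of $\xi$ on $[s,t]$ alone, and the same function serves for all starting points and all intervals of equal length.

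Our main theorem is the following.

THEOREM 1.3. *Let $X$ be an $\mathbb R^d$-valued additive functional whose $p$-variation on bounded intervals is almost surely finite, where $p\ge1$. For every noninteger $q>p$ there is a multiplicative functional $\mathbf X$ with first level $X$ which is almost surely a $q$-rough path. If $\xi$ and $X$ are continuous, then so is $\mathbf X$.*

*More generally, every $G^j$-valued multiplicative functional with $j<q$ and finite $p$-variation on bounded intervals extends to such an $\mathbf X$.*

Thus a Markovian rough path above $X$ exists exactly when $X$ has finite $p$-variation for some $p$. In particular, the theorem applies to every Lipschitz image of a process of class $\mathcal M(\beta,\gamma)$, for all noninteger $q>\max(1,\gamma/\beta)$.

COROLLARY 1.4. *Let $V_1,\dots,V_d$ be vector fields on $\mathbb R^e$, bounded together with their derivatives up to order $\lfloor q\rfloor+1$. Let $Y$ solve the rough differential equation $dY=V(Y)\,d\mathbf X$, with jumps traversed along one-parameter subgroups as in Chevyrev and Friz (2019). Then $(\xi,Y)$ is a time-homogeneous strong Markov process.*

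The functional is also a limit of corrected polygonal approximations. Put $t_i=i2^{-n}$.

COROLLARY 1.5. *Let $\mathbf X$ be the functional constructed for Theorem 1.3, and let $t$ be dyadic.*

(i) *There are Borel maps $\Sigma_n:E\times E\to T^{\lfloor q\rfloor}$ such that $\prod_{t_i<t}\Sigma_n(\xi_{t_i},\xi_{t_{i+1}})\to\mathbf X_t$ almost surely.*

(ii) *If $\xi$ and $X$ are continuous and $2<q<4$, there are Borel maps $b_n:E\to\mathfrak g_2$ with the following property. The Lévy area of the polygon through the points $X_{t_i}$, $t_i\le t$, plus $\sum_{t_i<t}b_n(\xi_{t_i})$, converges in probability to the area of $\mathbf X_t$.*

REMARK 1.6. The lift is not unique: even for Brownian motion one may add a linear drift to the area. We do not claim that our construction reproduces the lifts cited above, nor that $q=p$ is possible. Section 4 shows that the correction in Corollary 1.5(ii) is needed and that the Markov property cannot be omitted.

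The proof adds one level at a time. At level $k$ we build a lift that depends only on the future and then make it adapted. If $p<2k$, conditional expectations of its increments can be multiplied together. If $p>2k$, we instead correct each increment by means of a function of the state. This leaves a martingale error, which is now more regular than level $k$ requires.

Several ingredients have precedents. The induction on levels is that of Lyons and Victoir (2007). Lemma 2.2 is a one-sided form of their theorem; compare Nualart and Tindel (2011) and Broux and Zambotti (2022). Lemma 2.3 uses a decomposition in the style of Pisier and Xu (1988), and its part (b) is close to the stochastic sewing lemma of Lê (2020). The case $p>2k$ is a noncommutative version of the martingale–coboundary device of Gordin (1969). Locality of lifts has also been examined, for deterministic paths and fractional Brownian motion, in a preprint of Chevyrev and Ferrucci, which we cite from memory and do not use.

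We recall two facts from martingale theory. Write $\|\cdot\|_m$ for the $L^m$ norm, $L^{\infty-}=\bigcap_{m<\infty}L^m$ and $Y^*=\sup_t|Y_t|$. Part (i) is due to Lépingle (1976). For part (ii), see Dellacherie and Meyer (1982), Chapter VI.

LEMMA 1.7. *Let $1\le m<\infty$, and let the filtration satisfy the usual conditions.*

(i) *If $M$ is a martingale and $\varrho>2$, then $\|V_\varrho(M)\|_m\le C_{m,\varrho}\|[M]_\infty^{1/2}\|_m$.*

(ii) *Let $Y$ be a real càdlàg process, not necessarily adapted, with $Y_0=0$ and $V_1(Y)\in L^m$. Its optional projection ${}^oY$ and its dual optional projection $Y^o$ are càdlàg, and ${}^oY-Y^o$ is a martingale. Moreover, $\Delta Y^o={}^o(\Delta Y)$ and $\|V_1(Y^o)\|_m\le m\|V_1(Y)\|_m$.*

**2. Projections and related results.** In this section the Markov property is used only at deterministic times. The first lemma produces one functional from limits taken separately under each $P^x$. Given $\mathcal F^0_h$-measurable variables $\Gamma_h$, $h>0$, with values in $T^k$, put $\Gamma_{s,t}=\Gamma_{t-s}\circ\theta_s$. For the subdivision $s=t_0<\dots<t_n=t$ into equal parts, put
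$$\Gamma^n_{s,t}=\Gamma_{t_0,t_1}\cdots\Gamma_{t_{n-1},t_n}.$$

LEMMA 2.1. *Suppose that for every $x$ there is a càdlàg process $\mathbf Y^x$ in $G^k$, starting at $1$, such that $\Gamma^n_{s,t}\to\mathbf Y^x_{s,t}$ weakly in $L^2(P^x)$ for all $s<t$. Then there is a multiplicative functional which, under each $P^x$, is indistinguishable from $\mathbf Y^x$.*

PROOF. The formula $\nu^x(A)=\lim_nE^x[\Gamma^n_{0,t};A]$ defines a kernel on the countably generated $\sigma$-field $\mathcal F^0_t$, and $\nu^x\ll P^x$. Differentiation along finite partitions gives a density that is jointly measurable in $(x,\omega)$. Substituting $x=\xi_0(\omega)$, we obtain an $\mathcal F^0_t$-measurable $F_t$ with $F_t=\mathbf Y^x_t$ $P^x$-a.s. for every $x$.

Let $H$ and $H'$ be bounded and measurable for $\mathcal F^0_\infty$ and $\mathcal F^0_s$, respectively. Then
$$E^x[H'\,(H\circ\theta_s)\,\Gamma^n_{s,s+t}]=E^x[H'\,E^{\xi_s}(H\Gamma^n_{0,t})].$$
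The inner expectations converge pointwise to $E^{\xi_s}(HF_t)$ and are bounded in $L^2(P^x)$, so we may pass to the limit. Also $F_t\circ\theta_s\in L^2(P^x)$, by weak lower semicontinuity and Fatou's lemma. The variables $H'(H\circ\theta_s)$ are total in $L^2(P^x)$, hence $\mathbf Y^x_{s,s+t}=F_t\circ\theta_s$ $P^x$-a.s.

Finally, take right limits of $F_t$ along the rationals, using the constant path $1$ on the null set where this does not give a càdlàg path in $G^k$ starting at $1$. □

The next lemma is deterministic.

LEMMA 2.2. *Let $2\le k<p$. To each càdlàg path $\mathbf x$ in $G^{k-1}$ with $\mathbf x_0=1$ and $V_p(\mathbf x)<\infty$ one can assign, in a Borel way, two càdlàg lifts $\check{\mathbf x}$ and $\hat{\mathbf x}$ to $G^k$, starting at $1$, such that:*

(i) *$V_p(\check{\mathbf x})+V_p(\hat{\mathbf x})\le CV_p(\mathbf x)$, and both lifts are continuous wherever $\mathbf x$ is;*

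(ii) *$\check{\mathbf x}_t$ depends only on the restriction of $\mathbf x$ to $[0,t]$;*

(iii) *$\hat{\mathbf x}_{s,s+\cdot}$ is the second lift assigned to the path $\mathbf x_{s,s+\cdot}$.*

PROOF. First let $y:\mathbb R\to G^{k-1}$ satisfy $y_u=1$ for $u\le0$ and $\|y_{u,v}\|\le C|v-u|^{1/p}$. For $g\in G^{k-1}$, let $\iota(g)\in G^k$ have the same logarithm as $g$. Define
$$R(u,v)=\iota(y_u)^{-1}\iota(y_v)-\iota(y_{u,v})\in\mathfrak g_k.$$
This function is continuous and antisymmetric, and it vanishes if $u\le0$ or $v\le0$. By (1.1),
$$R_a(u,v):=R(u,v)+R(a,u)-R(a,v)=\iota(y_{a,v})-\iota(y_{a,u})\iota(y_{u,v}).$$
The right side is a polynomial in $\log y_{a,u}$ and $\log y_{u,v}$. It is homogeneous of degree $k$ under dilations and vanishes when $y_{u,v}=1$. Hence
$$|R_a(u,v)|\le C\,\mathrm{diam}\{a,u,v\}^{(k-1)/p}\,|u-v|^{1/p}.\tag{2.1}$$

For $n\in\mathbb Z$, let $\mu^n_u$ be the uniform law on $[u-2^{-n},u]$, and extend $R$ bilinearly to measures. Put
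$$F(u)=-\sum_{n\in\mathbb Z}R(\mu^n_u,\mu^{n+1}_u),\qquad \tilde y_u=\iota(y_u)+F(u).$$
The series converges as $n\to\infty$ by (2.1), since $R=R_0$. It converges as $n\to-\infty$ because $\mu^n_u((0,\infty))\le2^n|u|$. Clearly $\tilde y_u$ depends only on $y$ up to time $u$. For $a<b$, telescoping gives
$$\tilde y_{a,b}-\iota(y_{a,b})=R(a,b)+F(b)-F(a)=\sum_nD_n,$$
where
$$D_n=R(\mu^{n+1}_a,\mu^{n+1}_b)-R(\mu^n_a,\mu^n_b)+R(\mu^n_a,\mu^{n+1}_a)-R(\mu^n_b,\mu^{n+1}_b).$$
Replacing $R$ by $R_a$ does not change $D_n$, and we make this replacement. Choose $m$ with $2^{-m-1}<b-a\le2^{-m}$.

Let $n<m$. The expression for $D_n$ vanishes if $b$ is replaced by $a$, and that replacement moves each measure by at most $C2^{n-m}$ in total variation. So (2.1) gives $|D_n|\le C2^{-nk/p}2^{n-m}$. Since $k<p$, these bounds sum to at most $C2^{-mk/p}$.

In the sum over $n\ge m$, the first two terms of $D_n$ telescope to $R_a(a,b)-R_a(\mu^m_a,\mu^m_b)=O(2^{-mk/p})$. The other two are $O(2^{-m(k-1)/p}2^{-n/p})$ by (2.1). Altogether,
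$$\|\tilde y_{a,b}\|\le C|b-a|^{1/p}.\tag{2.2}$$

Now put $c(t)=v_p(\mathbf x;[0,t])$ and $\bar c(t)=v_p(\mathbf x;[t,\infty))$. Superadditivity of $v_p$ forces $v_p(\mathbf x;[t,t+\varepsilon])\to0$ as $\varepsilon\downarrow0$, and likewise on the left at continuity points and at infinity. Since $V_p$ is subadditive, $c$ and $\bar c$ are càdlàg and continuous wherever $\mathbf x$ is. Also $\bar c(\infty)=0$, and $\mathbf x_\infty$ exists.

We have $\|\mathbf x_{s,t}\|^p\le c(t)-c(s)$, so $y_{c(t)}=\mathbf x_t$ defines a $1/p$-Hölder map on the closure of the range of $c$. On each gap $(a,b)$, put
$$y_{a+\lambda(b-a)}=y_a\exp(\lambda\log y_{a,b}),\qquad 0\le\lambda\le1,$$
and extend $y$ by constants outside $[0,c(\infty)]$. The Hölder bound persists, because $\|\exp(\lambda\log g)\|\le C\lambda^{1/(k-1)}\|g\|$. Set $\check{\mathbf x}_t=\tilde y_{c(t)}$.

For the second lift, construct $y$ in the same way from $y_{\bar c(t)}=\mathbf x_\infty^{-1}\mathbf x_t$, and set $\hat{\mathbf x}_t=\tilde y_{\bar c(0)}^{-1}\tilde y_{\bar c(t)}$. Property (i) follows from (2.2). Properties (ii) and (iii) hold because $\tilde y_u$ depends only on $y$ up to time $u$. □

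We next show that projection almost preserves $r$-variation. The appropriate projection depends on the sign of $r-2$.

LEMMA 2.3. *Let $1<r<r'$. Let $Z$ be a real càdlàg process, not necessarily adapted, with $Z_0=0$ and $V_r(Z)\in L^{\infty-}$.*

(a) *If $r>2$, then $V_{r'}({}^oZ)\in L^{\infty-}$.*

(b) *If $r<2$, there is an adapted càdlàg process $U$ with $U_0=0$ and $V_{r'}(U)\in L^{\infty-}$ such that, as the mesh of a partition $(t_i)$ of $[s,t]$ tends to $0$,*
$$\sum_iE[Z_{t_{i+1}}-Z_{t_i}\mid\mathcal F_{t_{i+1}}]\to U_t-U_s\qquad\text{weakly in }L^2.$$

*If $Z$ and all martingales are continuous except at a stopping time $\zeta$, then so are ${}^oZ$ and $U$.*

PROOF. As in the preceding proof, write $Z=z\circ c$, where $c(t)=v_r(Z;[0,t])$ and $z$ is $1/r$-Hölder on $[0,c(\infty)]$. Let $z_n$ interpolate $z$ linearly at $2^n+1$ equally spaced points, let $z_{-1}=0$, and put $Z^n=(z_n-z_{n-1})\circ c$. Then $Z=\sum_{n\ge0}Z^n$ and
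$$(Z^n)^*\le\Theta\delta,\qquad V_1(Z^n)\le\Theta\delta K,$$
where $\delta=2^{-n/r}$, $K=2^n$ and $\Theta=CV_r(Z)$.

Put $O={}^oZ^n$, $U^n=(Z^n)^o$ and $M=O-U^n$. We write $A\lesssim b$ if $\|A\|_m\le C_mb$ for every $m$, with $C_m$ independent of $n$ and of the filtration. Doob's inequality and Lemma 1.7(ii) give
$$O^*\lesssim\delta,\qquad(\Delta U^n)^*\lesssim\delta,\qquad V_1(U^n)\lesssim\delta K.$$
We have $[M]\le2[O]+2[U^n]$ and $[U^n]_\infty\le(\Delta U^n)^*V_1(U^n)$, while
$$[O]_\infty=O_\infty^2-2\int O_-\,dU^n-2\int O_-\,dM.$$
By the Burkholder–Davis–Gundy and Hölder inequalities,
$$\|[M]_\infty\|_m\le C\delta^2K+C\delta\,\|[M]_\infty\|_m^{1/2}.$$
The left side is finite, so $[M]_\infty^{1/2}\lesssim\delta K^{1/2}$. By Lemma 1.7(i), $V_\varrho(M)\lesssim\delta K^{1/2}$ for each $\varrho>2$.

An increment of $U^n$ exceeding $4O^*$ in absolute value is at most twice the corresponding increment of $M$. Therefore
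$$v_\varrho(U^n)\le2^\varrho v_\varrho(M)+(4O^*)^{\varrho-1}V_1(U^n),$$
and we conclude that
$$V_\varrho(U^n)+V_\varrho(O)\lesssim\delta K^{1/2}.\tag{2.3}$$

(a) Choose $2<\varrho<2r'/r$. Then
$$V_{r'}(O)\le V_\varrho(O)^{\varrho/r'}(2O^*)^{1-\varrho/r'}\lesssim\delta K^{\varrho/(2r')},$$
which is summable in $n$.

(b) We may assume $r'<2$. Define $\vartheta$ by $1/r'=1-\vartheta+\vartheta/\varrho$. Hölder's inequality gives
$$V_{r'}(U^n)\le V_1(U^n)^{1-\vartheta}V_\varrho(U^n)^\vartheta\lesssim\delta K^{1-\vartheta/2}.$$
As $\varrho\downarrow2$, the exponent $1-\vartheta/2$ tends to $1/r'<1/r$. So the bound is summable for $\varrho$ close to $2$. Put $U=\sum_nU^n$.

Let $H\in L^2$ and $H_u=E[H\mid\mathcal F_u]$. By right-continuity and dominated convergence,
$$E\sum_iH_{t_{i+1}}(Z^n_{t_{i+1}}-Z^n_{t_i})\to E\int_{(s,t]}H_u\,dZ^n_u=E[H(U^n_t-U^n_s)].$$
This is the asserted weak convergence for $Z^n$. Applying (2.3) in the discrete filtration $(\mathcal F_{t_i})$ bounds the $L^2$ norm of the corresponding sum by $C2^{-n(1/r-1/2)}$, uniformly in the partition. We may therefore sum over $n$.

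Under the last hypothesis of the lemma, $\Delta U^n={}^o(\Delta Z^n)$ and $\Delta M$ vanish off $\zeta$. Uniform limits retain this property. □

The last lemma supplies moments without destroying the Markov property. Its final step is the oscillation count of Manstavičius (2004).

LEMMA 2.4. *Let $\mathbf X$ be a multiplicative functional with $V_p(\mathbf X)<\infty$ almost surely, and let $p'>p$. There is a Markov family $(Q^x)$, with $Q^x$ equivalent to $P^x$, such that $V_{p'}(\mathbf X)\in L^{\infty-}(Q^x)$ for every $x$.*

PROOF. Put $v(t)=v_p(\mathbf X;[t,\infty))$ and let $w$ be the optional projection of $e^{-v}$. It is a càdlàg submartingale with $w_\infty=1$. For each $t$, almost surely $w_t=E^{\xi_t}e^{-v(0)}$. Also $\inf_tw_t>0$, since $w$ dominates the positive martingale $E[e^{-v(0)}\mid\mathcal F_t]$.

The function $\phi(u)=e^{2-2/u}$ is increasing and convex on $(0,1]$. So $y=\phi(w)$ is a bounded submartingale with $y_\infty=1$. Let $B$ be its predictable compensator. With $H_u$ as in the preceding proof,
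$$E\Big[H\sum_iE[y_{t_{i+1}}-y_{t_i}\mid\mathcal F_{t_i}]\Big]=E\sum_iH_{t_i}(B_{t_{i+1}}-B_{t_i})\to E\int_{(s,t]}H_{u-}\,dB_u=E[H(B_t-B_s)].$$
Each conditional expectation on the left is a function of $\xi_{t_i}$ and $t_{i+1}-t_i$. By Lemma 2.1 with $d=k=1$, $B$ is an additive functional. Hence so are
$$\Lambda^0_t=\int_{(0,t]}\frac{dB_u}{y_{u-}},\qquad\Lambda_t=\Lambda^0_t+\sum_{u\le t}\|\mathbf X_{u-,u}\|^p,$$
and $\Lambda_\infty<\infty$ almost surely. Define
$$dQ^x=e^{-\Lambda_\infty}\,dP^x\big/E^xe^{-\Lambda_\infty}.$$
Additivity of $\Lambda$ and Bayes' formula show that $(Q^x)$ is Markov. The density is bounded, and $\Lambda_\infty\in L^{\infty-}(Q^x)$.

Since $\Lambda^0$ is predictable,
$$d(e^{-\Lambda^0}y)=e^{-\Lambda^0}dy+y_-\,de^{-\Lambda^0},\qquad de^{-\Lambda^0}\le-e^{-\Lambda^0}d\Lambda^0.$$
Thus $e^{-\Lambda^0}y$ is a $P^x$-supermartingale. Stopping when $y$ first falls below $\varepsilon$ gives $E^x[e^{-\Lambda^0_\infty};\inf y<\varepsilon]\le\varepsilon$. Consequently $W=\sup_t1/w_t$ has an exponential tail under $Q^x$.

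For $0<a\le1$, put $\tau_0=0$ and $\tau_{i+1}=\inf\{t>\tau_i:\|\mathbf X_{\tau_i,t}\|>a\}$. Let $N_a$ be the number of finite $\tau_i$ with $i\ge1$. If $\tau_{i+1}<\infty$, then $v(\tau_i)\ge a^p+v(\tau_{i+1})$, so
$$\tfrac12a^pe^{-v(\tau_{i+1})}\le e^{-v(\tau_{i+1})}-e^{-v(\tau_i)}.$$
The increasing process $\frac12a^p\sum_{i\ge1}e^{-v(\tau_i)}\mathbf 1_{\{\tau_i\le t\}}$ is therefore bounded by $1$. By Lemma 1.7(ii), the terminal value
$$S_a=\tfrac12a^p\sum_{i=1}^{N_a}w_{\tau_i}$$
of its dual optional projection has $L^m(P^x)$ norm at most $m$. As $a^pN_a\le2WS_a$, the variables $a^pN_a$ are bounded in every $L^m(Q^x)$, uniformly in $a$.

If $\|\mathbf X_{s,t}\|>2a$, then $(s,t]$ contains some $\tau_i$. Moreover, no increment exceeds $2+N_1(1+\Lambda_\infty^{1/p})$. Sorting the increments of a partition by size gives
$$v_{p'}(\mathbf X)\le4^{p'}\sum_{n\ge0}2^{-np'}N_{2^{-n}}+N_1\big(2+N_1(1+\Lambda_\infty^{1/p})\big)^{p'}.$$
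The right side belongs to $L^{\infty-}(Q^x)$. □

**3. Proof of Theorem 1.3.** We first add one level under a moment assumption. This step, too, uses the Markov property only at deterministic times.

LEMMA 3.1. *Let $2\le k<p<p'$ and $p\ne2k$. Let $\mathbf X$ be a $G^{k-1}$-valued multiplicative functional with $V_p(\mathbf X)\in L^{\infty-}(P^x)$ for every $x$. Then $\mathbf X$ lifts to a $G^k$-valued multiplicative functional $\mathbf X'$ with $V_{p'}(\mathbf X')\in L^{\infty-}(P^x)$ for every $x$. If $\mathbf X$ and all martingales are continuous except at a stopping time $\zeta$, then so is $\mathbf X'$.*

PROOF. Apply Lemma 2.2 to the paths of $\mathbf X$. The lift $\check{\mathbf X}$ is adapted. By (1.2) and Lemma 2.2(iii), $\hat{\mathbf X}_{s,s+t}=\hat{\mathbf X}_t\circ\theta_s$ almost surely, also for $t=\infty$. Put
$$Z=\hat{\mathbf X}-\check{\mathbf X},\qquad r=p/k,\qquad r'=p'/k.$$
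The process $Z$ takes values in $\mathfrak g_k$. By (1.1), $Z_t-Z_s=\hat{\mathbf X}_{s,t}-\check{\mathbf X}_{s,t}$. Hence $V_r(Z)\le CV_p(\mathbf X)^k$, and Lemma 2.3 applies to each coordinate of $Z$.

We shall find variables $\Gamma_h$, independent of $x$, such that under each $P^x$
$$\Gamma^n_{s,t}\to\check{\mathbf X}_{s,t}+D_t-D_s\qquad\text{weakly in }L^2,\tag{3.1}$$
where $D$ is a càdlàg $\mathfrak g_k$-valued process with $D_0=0$ and $V_{r'}(D)\in L^{\infty-}$. The limit in (3.1) is the increment of $\mathbf X'=\check{\mathbf X}+D$. By Lemma 2.1, $\mathbf X'$ is then a multiplicative functional, and
$$V_{p'}(\mathbf X')\le V_p(\check{\mathbf X})+CV_{r'}(D)^{1/k}.$$

*Case* 1. $r<2$. Let $\omega\oplus_h\omega'$ follow $\omega$ until time $h$ and $\omega'$ afterward. Put
$$\Gamma_h(\omega)=\int\hat{\mathbf X}_h(\omega\oplus_h\omega')\,P^{\xi_h(\omega)}(d\omega'),$$
with the value $1$ where the integral is undefined. By the Markov property,
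$$\Gamma_{s,t}=E[\hat{\mathbf X}_{s,t}\mid\mathcal F_t]=\check{\mathbf X}_{s,t}+E[Z_t-Z_s\mid\mathcal F_t].$$
Multiplying and using (1.1), we get
$$\Gamma^n_{s,t}=\check{\mathbf X}_{s,t}+\sum_iE[Z_{t_{i+1}}-Z_{t_i}\mid\mathcal F_{t_{i+1}}].$$
Lemma 2.3(b) gives (3.1) with $D=U$.

*Case* 2. $r>2$. Put $\psi(x)=E^x\hat{\mathbf X}_\infty$. This element of $T^k$ has scalar part $1$ and is therefore invertible. Let $\Pi:T^k\to\mathfrak g_k$ take the component of degree $k$ and project it orthogonally onto $\mathfrak g_k$. For any $g\in G^k$ above $\mathbf X_{s,t}$, define
$$\Gamma_{s,t}=g-\Pi\big(\psi(\xi_s)^{-1}g\,\psi(\xi_t)\big).\tag{3.2}$$
Replacing $g$ by $g+z$ with $z\in\mathfrak g_k$ adds $z$ to both terms, so (3.2) does not depend on $g$. It is thus a fixed Borel function of $(\xi_s,\mathbf X_{s,t},\xi_t)$, and has the form required in Lemma 2.1.

Consider the martingale $\mathbf M_t=E[\hat{\mathbf X}_\infty\mid\mathcal F_t]$. By (1.1), $\hat{\mathbf X}_\infty=\check{\mathbf X}_t\hat{\mathbf X}_{t,\infty}+Z_t$. The Markov property gives
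$$\mathbf M_t=\check{\mathbf X}_t\,\psi(\xi_t)+{}^oZ_t,$$
and hence
$$\mathbf M_s^{-1}\mathbf M_t=\psi(\xi_s)^{-1}\check{\mathbf X}_{s,t}\,\psi(\xi_t)+{}^oZ_t-{}^oZ_s.$$
Take $g=\check{\mathbf X}_{s,t}$ in (3.2). Since $\Pi(1)=0$,
$$\Gamma_{s,t}=\check{\mathbf X}_{s,t}+{}^oZ_t-{}^oZ_s-\Pi\big(\mathbf M_s^{-1}(\mathbf M_t-\mathbf M_s)\big).$$
By (1.1) again,
$$\Gamma^n_{s,t}=\check{\mathbf X}_{s,t}+{}^oZ_t-{}^oZ_s-\Pi\sum_i\mathbf M_{t_i}^{-1}(\mathbf M_{t_{i+1}}-\mathbf M_{t_i}).$$

The inverse $\mathbf M^{-1}$ is a polynomial in $\mathbf M$, and $\mathbf M^*$ and $[\mathbf M]_\infty$ belong to $L^{\infty-}$. So the Riemann sums converge in $L^2$, and (3.1) holds with
$$D={}^oZ-L,\qquad L=\Pi\int\mathbf M_-^{-1}\,d\mathbf M.$$
Here $V_{r'}({}^oZ)\in L^{\infty-}$ by Lemma 2.3(a). Since $r'>2$ and $[L]_\infty\in L^{\infty-}$, Lemma 1.7(i) gives $V_{r'}(L)\in L^{\infty-}$.

In both cases, the continuity assertion follows from Lemmas 2.2(i) and 2.3. □

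We now prove Theorem 1.3 in its general form. Let $\mathbf X$ be the given $G^j$-valued functional and let $N=\lfloor q\rfloor$. We may assume $j<N$. Choose
$$\max(p,N)<p_j<p_{j+1}<\dots<p_N=q.$$
None of these exponents is an integer.

Kill $\xi$ at an independent exponential time $\zeta$ of mean $1$, sending it to an isolated cemetery point, and freeze $\mathbf X$ at $\mathbf X_{\zeta-}$. This gives a multiplicative functional of the killed process, with finite $p$-variation on all of $[0,\infty)$. Lemma 2.4 provides an equivalent Markov family $(Q^x)$ under which its $p_j$-variation has all moments. Apply Lemma 3.1 under $(Q^x)$ for $k=j+1,\dots,N$. We obtain a $G^N$-valued multiplicative functional $\mathbf X'$ of the killed process with $V_q(\mathbf X')\in L^{\infty-}(Q^x)$.

The properties in Definition 1.1 depend only on null sets, so they also hold under the killed laws. Evaluate the $\mathcal F^0_t$-measurable versions of $\mathbf X'_t$ on the original paths, and take right limits along the rationals. Conditionally on $\zeta>u$, the killed process has the law of $\xi$ on $[0,u]$. Therefore (1.2), the finiteness of the $q$-variation and the identification of the first $j$ levels pass to the original process on every bounded interval.

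Suppose finally that $\xi$ and the given functional are continuous. By Lemma 3.1, it suffices to show that $Q^x$-martingales are continuous except at $\zeta$. For the original process and bounded $H$, the process
$$t\mapsto\int H(\omega\oplus_t\omega')\,P^{\xi_t(\omega)}(d\omega')$$
is a Borel function of $t$ and the stopped path, hence predictable. By the strong Markov property and the section theorem, it is indistinguishable from the martingale $E[H\mid\mathcal F_t]$. A predictable martingale is continuous, so all martingales of $\xi$ are continuous.

For the killed process, the martingale with bounded terminal value $H$ is constant after $\zeta$. Before $\zeta$ it equals
$$e^t\,E\Big[\int_t^\infty e^{-u}H(\xi\text{ killed at }u)\,du\;\Big|\;\mathcal F_t\Big],$$
which is continuous by Lemma 1.7(ii). Bounded $Q^x$-martingales are ratios of two such martingales, and the general case follows by approximation. Theorem 1.3 is proved. □

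PROOF OF COROLLARY 1.4. We first extend (1.2) to a stopping time $\tau$, by a Fubini argument going back to Walsh (1972). Let $\Omega'$ be the set of paths for which $\mathbf X_{s,s+\cdot}=\mathbf X\circ\theta_s$ for Lebesgue-almost every $s$. It has probability $1$ under each $P^x$. By the strong Markov property, almost surely on $\{\tau<\infty\}$ both $\omega$ and $\theta_\tau\omega$ belong to $\Omega'$. Then
$$\mathbf X_{\tau+u,\tau+u+\cdot}=\mathbf X\circ\theta_{\tau+u}=\mathbf X_{u,u+\cdot}\circ\theta_\tau$$
for almost every $u$. Letting $u\downarrow0$ gives $\mathbf X_{\tau,\tau+\cdot}=\mathbf X\circ\theta_\tau$.

For the stated vector fields the equation has a unique solution $Y_t=\Phi_t(Y_0,\mathbf X)$. The map $\Phi$ is Borel and nonanticipating, and satisfies
$$\Phi_{s+t}(y,\mathbf x)=\Phi_t(\Phi_s(y,\mathbf x),\mathbf x_{s,s+\cdot})$$
[Lyons (1998); Chevyrev and Friz (2019)]. Thus $Y_{\tau+t}=\Phi_t(Y_\tau,\mathbf X\circ\theta_\tau)$, and the strong Markov property of $\xi$ gives that of $(\xi,Y)$. □

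PROOF OF COROLLARY 1.5. We work with the killed process under $(Q^x)$, writing $\mathbf X$ for $\mathbf X'$, and restrict to $\{\zeta>t\}$ at the end. Let $h=2^{-n}$.

(i) Let $\Sigma_n(x,y)$ be a Borel version of $E_{Q^x}[\mathbf X_h\mid\xi_h=y]$. Given the variables $\xi_{t_i}$, the path segments between them are conditionally independent. So the product in (i) equals $E_{Q^x}[\mathbf X_t\mid\xi_{t_i},\,t_i\le t]$. The martingale convergence theorem applies.

(ii) Freeze $\mathbf X$ at $\mathbf X_{\zeta-}$, which makes it continuous. Let $A_{s,t}$ be the second level of $\log\mathbf X_{s,t}$, and put $b_n(x)=E_{Q^x}A_{0,h}$. By (1.1), $A_{0,t}$ is the polygonal area plus $\sum_iA_{t_i,t_{i+1}}$. The terms $A_{t_i,t_{i+1}}-b_n(\xi_{t_i})$ are martingale differences, so the second moment of their sum is at most $E_{Q^x}\sum_i|A_{t_i,t_{i+1}}|^2$. This tends to $0$ by dominated convergence, because $q/2<2$ and $\mathbf X$ is continuous. □

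**4. Examples.** We give one class of applications and then two examples showing the limits of the results.

Suppose that $\xi$ satisfies the sub-Gaussian bound
$$P^x(\rho(x,\xi_h)\ge a)\le C\exp\{-c(a^w/h)^{1/(w-1)}\}$$
for some $w\ge2$, as diffusions on many fractals do. The right side is at most $Kh/a^w$, so $\xi$ is of class $\mathcal M(1,w)$. If $f:E\to\mathbb R^d$ is Hölder continuous of order $\eta\le1$, then $f(\xi)$ has finite $p$-variation for $p>w/\eta$. Theorem 1.3 and Corollary 1.4 apply for every noninteger $q>w/\eta$. This includes the range $w/\eta\ge4$, and symmetry plays no role. The same reasoning applies to Hölder images of the Lévy-type processes of Manstavičius and Schnurr (2016).

Next let $\xi$ rotate around the unit circle with period $1$, and let $f(z)=\sum_{j\ge0}2^{-j/p}z^{2^j}$ with $2<p<4$. Then $f(\xi)$ has finite $p$-variation. The area of its polygonal approximation with $2^n$ steps on $[0,1]$ is
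$$\tfrac12\sum_{j<n}2^{-2j/p}\,2^n\sin(2\pi2^{j-n}).$$
All terms are nonnegative, and the one with $j=n-2$ tends to infinity. So the correction in Corollary 1.5(ii) cannot be dropped.

Finally, we show that finite variation alone does not yield a lift with the property in Remark 1.2.

PROPOSITION 4.1. *Let $q>4$, so that $1+3q/4<q$. There is a continuous planar process $X$ on $[0,1]$ with the following properties. Its $p$-variation is finite for every $p>1+3q/4$. If $\mathbf X$ is any $G^2$-valued lift such that each $\mathbf X_{s,t}$ is almost surely a measurable function of the restriction of $X$ to $[s,t]$, then $v_q(\mathbf X;[0,1])=\infty$ almost surely.*

PROOF. For $n\ge1$, put
$$L=2^n,\qquad a=4^{-n},\qquad K=\lceil8^{(n+1)q/2}\rceil.$$
Then $Ka^2\ge2$ and $K(La^2/8)^{q/2}\ge1$. A *loop* consists of a cell of $a\mathbb Z^2$ inside $[0,La]^2$, a starting corner and an orientation $\epsilon=\pm1$. There are $8L^2$ loops.

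In a *trial*, the process chooses a loop uniformly and moves straight from the origin to the starting corner. It runs $K$ times around the cell at constant speed, using $4K$ fixed time slots, one per edge. It then returns straight to the origin. Perform $L^2$ trials for each $n$, all independent, on consecutive deterministic intervals filling $[0,1)$, and put $X_1=0$. Since $X$ vanishes between trials,
$$v_p(X;[0,1])\le C\sum_nL^2\big(Ka^p+(La)^p\big),$$
which is finite for $p>1+3q/4$.

Fix a trial. By the hypothesis on $\mathbf X$, its area in slot $j$ is a deterministic function $b_j(e)$ of the directed edge $e$ traversed in that slot. For a loop $\ell$ with edges $e_j(\ell)$, the area over all $4K$ slots is
$$A(\ell)=\epsilon_\ell Ka^2+\sum_jb_j(e_j(\ell)).$$
Multiply by $\epsilon_\ell$ and sum over $\ell$. In each slot, every interior directed edge is used by exactly one loop of each orientation, so these terms cancel. Only the $8L$ directed boundary edges remain, and
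$$8L^2Ka^2\le\sum_\ell|A(\ell)|+\sum_{j=1}^{4K}\ \sum_{e\text{ on the boundary}}|b_j(e)|.$$

Suppose that $|A(\ell)|<1$ for every $\ell$. Then the $32LK$ terms of the last sum have mean at least $La^2/8$. By Jensen's inequality, their $(q/2)$th powers sum to at least $32L$. These terms belong to at most $32L$ loops, so some loop satisfies $\sum_j|b_j(e_j(\ell))|^{q/2}\ge1$.

In either case, each trial has a deterministic loop whose selection contributes at least a constant $c_q>0$ to $v_q(\mathbf X)$. That loop is selected with probability $1/(8L^2)$. The trials are independent and these probabilities have infinite sum, so the Borel–Cantelli lemma completes the proof. □
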